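\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Equivalence of large Gaussian graphical models\\
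to Gaussian sequence models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare $n$ observations from a $p$-dimensional Gaussian graphical model
with the sequence model in which the entries of the precision matrix are
observed in independent Gaussian noise. The graph is arbitrary, with maximum
degree $d$, and the eigenvalues are bounded away from zero and infinity. We
prove that each experiment can be simulated from the other, with vanishing
total variation error and a constant factor change in sample size, if and only
if $d+\log p=O(n)$. When $d+\log p=o(n)$, the factor can be made $1+o(1)$ by
giving the noise the inverse Fisher information as its covariance. Risk bounds
for every bounded loss, every submodel and every prior therefore transfer
between the two settings, even when $p$ is exponentially large. We also obtain
normal credible sets of arbitrary shape that have efficient covariance and
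uniformly correct coverage. For approximately banded precision matrices we give
a necessary and sufficient condition for the equivalence under every decay
profile. For polynomial decay of index $\alpha>1$ it reads
$p=o(n^{2\alpha-1})$. For sparse matrices with an unknown graph the condition
is $p=O(n)$.
\end{abstract}

\section{Introduction}

A $p\times p$ precision matrix can be estimated from far fewer than $p$
observations when it has a graphical structure. The theory of this phenomenon
has been developed one problem at a time, with separate arguments for each
matrix class, loss function and prior. The answers repeatedly resemble those of
a much simpler model, in which each entry of the matrix is seen with
independent normal noise of variance about $1/n$. It is natural to ask whether
the two statistical problems are in fact the same, and how far into the regime
$p\gg n$ this can remain true.

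Rates for banding and tapering estimators were obtained in \cite{BL,CZZ,HN},
and entrywise asymptotic normality for sparse precision matrices in
\cite{RSZZ}. On the Bayesian side, Banerjee and Ghosal \cite{BG} placed a
$G$-Wishart prior on $k$-banded precision matrices. They derived the posterior
rate $k^{5/2}(n^{-1}\log p)^{1/2}$, plus an approximation error, in the
$L_\infty$-operator norm. Related results for decomposable graphs and for
priors on the Cholesky factor appear in \cite{XKG,LL}. Normal approximations to
the whole posterior \cite{Ghosal,SKGW} have been established under strong
restrictions on the growth of $p$.

The tool for identifying two statistical problems is Le Cam's comparison of
experiments \cite{LeCam86}. Equivalence to Gaussian shift models is known for
nonparametric regression \cite{BrownLow}, density estimation \cite{Nussbaum}
and spectral density estimation \cite{GNZ}. The closest result to ours is due
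to Butucea, Meister and Rohde \cite{BMR}. They treat Gaussian covariance
experiments whose number of parameters grows at a moderate polynomial rate. In
large graphical models there is an obvious obstacle, since the sufficient
statistic is far from normal. A Wishart matrix is close in total variation to a
Gaussian matrix only when $p^3=o(n)$ \cite{BDER,JL}. Its restriction to a graph
has thresholds governed by subgraph counts \cite{BBH}.

In this paper we show that the obstacle disappears once a vanishing fraction of
the observations may be given up. For every graph, decomposable or not, the
relevant measure of size is then $d+\log p$, where $d$ is the maximum degree.
The total number of parameters plays no further role. We prove that this
condition is sharp. We also determine exactly when the equivalence extends to
the approximately banded classes of \cite{BG}, and to sparse matrices whose
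graph is unknown.

Comparing experiments through additional observations goes back to Le Cam
\cite{LeCam74} and Mammen \cite{Mammen}. Lou, Bresler and Pananjady
\cite{LBP1,LBP2} showed that a loss of signal strength can buy very accurate
reductions to and from Gaussian location models, by way of nearly positive
signed kernels. Reductions involving spiked covariance models are given in
\cite{BB,BH}. Our construction is different. We build positive measures whose
cumulants cancel those of the Wishart law up to a high order. Each is a mixture
of normal laws, indexed by auxiliary Gaussian vectors attached to the complex
zeros of a Taylor polynomial. The error is bounded by the familiar combination
of interpolation, moment matching and Gaussian smoothing, arranged so that the
dimension enters only through operator norms and a polynomial prefactor.

Section \ref{sec:prelim} collects preliminaries, and Section \ref{sec:model}
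defines the experiments. The results for a given graph and their Bayesian
consequences are in Section \ref{sec:main}. Section \ref{sec:band} treats
approximate banding and unknown graphs. Section \ref{sec:proofs} contains the
proofs, and three auxiliary lemmas are deferred to the Appendix.

\section{Notations and preliminaries on statistical experiments}
\label{sec:prelim}

Symmetric matrices carry the inner product $\ip{H}{H'}=\tr(HH')$, extended
bilinearly to complex matrices. We write $|\cdot|$ for Euclidean and Frobenius
norms, $\|\cdot\|$ for the $L_2$-operator norm, and $\preceq$ for the order of
quadratic forms. The identity matrix is $I$, and the identity operator on a
space of matrices is $\Id$. For a graph $G$ on $\{1,\ldots,p\}$, let $\cM_G$ be
the space of symmetric matrices whose off-diagonal entries vanish outside the
edges of $G$. Total variation distance is $\tv(P,Q)=\sup_A|P(A)-Q(A)|$.

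A number $\ve_0\in(0,1/2]$ is fixed throughout. The letters $c$ and $C$ denote
positive constants that depend only on $\ve_0$ and may change between
occurrences.

\subsection{Comparison of experiments}

For experiments $\cE=(P_\theta)$ and $\cF=(Q_\theta)$ on a common parameter
set, the deficiency is
\[
\delta(\cE,\cF)=\inf_{\mathsf K}\sup_\theta\tv(\mathsf KP_\theta,Q_\theta),
\]
where $\mathsf K$ ranges over Markov kernels that do not depend on $\theta$.
Put $\Delta(\cE,\cF)=\max\{\delta(\cE,\cF),\delta(\cF,\cE)\}$, and write
$\cE\cong\cF$ if this is zero. The product $\cE\otimes\cF$ consists of
independent observations from the two experiments. Deficiency satisfies the
triangle inequality, and it does not increase when both arguments are
multiplied by the same experiment.

If $\delta(\cE,\cF)<\eta$ and the loss takes values in $[0,1]$, then every
decision rule in $\cF$ has a counterpart in $\cE$ whose risk differs by at most
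$\eta$ at every parameter. The counterpart applies the kernel and then the
rule.

\subsection{Natural exponential families}

Let $\nu$ be a finite positive measure on a Euclidean space $L$, with Laplace
transform finite on the parameter set. Write $\nu_\theta$ for the probability
measure proportional to $e^{\ip{\theta}{t}}\nu(dt)$, and $\cF(\nu)$ for the
experiment $(\nu_\theta)$. Translating $\nu$ gives an equivalent experiment. In
$\cF(\mu)\otimes\cF(\nu)$ the sum of the two observations is sufficient and has
law $(\mu*\nu)_\theta$. Hence
\begin{equation}\label{conv}
\cF(\mu*\nu)\cong\cF(\mu)\otimes\cF(\nu).
\end{equation}
We write $\g_v=\N(0,v\,\Id)$, so that $(\g_v)_\theta=\N(v\theta,v\,\Id)$.

\section{Model assumptions and the Gaussian experiments}\label{sec:model}

The experiment $\cE_n$ consists of independent vectors
$X_1,\ldots,X_n\sim\N_p(0,\Omega^{-1})$. In the sequence model $\cG_N$, for
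real $N>0$, we observe the symmetric matrix $Y$ with independent entries
\[
Y_{ii}\sim\N(\omega_{ii},2/N),\qquad Y_{ij}\sim\N(\omega_{ij},1/N),\quad i<j.
\]
Note that $\cG_{N+N'}\cong\cG_N\otimes\cG_{N'}$. Let $p$ and the parameter set
depend on $n$. We call sampling and the sequence model \emph{equivalent up to
constants} if there is a fixed integer $A$ such that
\begin{equation}\label{equiv}
\delta(\cE_{An},\cG_n)\to0\quad\text{and}\quad\delta(\cG_{An},\cE_n)\to0 .
\end{equation}

For a graph $G$ with maximum degree $d$, put
\[
\cP_G(\ve_0)=\{\Omega\in\cM_G:\ \ve_0I\preceq\Omega\preceq\ve_0^{-1}I\},
\qquad D=d+\log(enp).
\]
To retain sharp constants, the noise must reflect the Fisher information. At
$\Omega_0=\Sigma_0^{-1}$ this is the operator on $\cM_G$ defined by
$\ip{H}{\mathcal I(\Omega_0)H}=\frac12\tr(H\Sigma_0H\Sigma_0)$. Let
$\cG_N^{\Omega_0}$ be the Gaussian shift experiment on $\cM_G$ given by
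\[
Y\sim\N\bigl(\Omega,\{N\mathcal I(\Omega_0)\}^{-1}\bigr).
\]
When $\Omega\in\cM_G$, the entries of the sequence model outside $G$ are pure
noise, so $\cG_N\cong\cG_N^I$. For $\Omega_0\in\cP_G(\ve_0)$ we have
$\mathcal I(\Omega_0)\preceq\ve_0^{-2}\mathcal I(I)$. Adding independent noise
therefore gives
\begin{equation}\label{addnoise}
\delta\bigl(\cG_N,\cG^{\Omega_0}_{\ve_0^2N}\bigr)=0.
\end{equation}

The information varies over $\cP_G(\ve_0)$, so a global statement with sharp
constants needs a small pilot stage. Given $r>0$, fix a finite $(r/4)$-net of
$\cP_G(\ve_0)$ in the operator norm. In the two-stage Gaussian experiment
$\cH_N$ we first observe $Y_0$ from $\cG_{rn}$ and let $\widehat\Omega_0$ be a
point of the net closest to $Y_0$, with the entries of $Y_0$ outside $G$ set to
zero. We then observe $\widehat\Omega$ from $\cG_N^{\widehat\Omega_0}$.

\section{Main results}\label{sec:main}

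Our first theorem identifies the graphs for which the graphical model is a
sequence model.

\begin{theorem}\label{thm:main}
If $n\ge CD$, then on $\cP_G(\ve_0)$
\begin{equation}\label{mainbounds}
\delta(\cE_n,\cG_{cn})\le e^{-cn},\qquad\delta(\cG_{Cn},\cE_n)\le e^{-cn}.
\end{equation}
For any sequence of graphs, sampling and the sequence model are equivalent up
to constants on $\cP_G(\ve_0)$ if and only if $d+\log p=O(n)$.
\end{theorem}

Below this boundary, asymptotically no information is lost in either direction.

\begin{theorem}\label{thm:sharp}
Let $C(D/n)^{1/3}\le r\le c$.
\begin{enumerate}
\item[(a)] For every $\Omega_0\in\cP_G(\ve_0)$, on the set
$\Theta(\Omega_0,r)=\{\Omega\in\cP_G(\ve_0):\|\Omega-\Omega_0\|\le r\}$,
\[
\delta\bigl(\cE_n,\cG^{\Omega_0}_{(1-Cr)n}\bigr)\le e^{-cnr^3},\qquad
\delta\bigl(\cG^{\Omega_0}_{(1+Cr)n},\cE_n\bigr)\le e^{-cnr^3}.
\]
\item[(b)] On the whole of $\cP_G(\ve_0)$,
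\[
\delta\bigl(\cE_n,\cH_{(1-Cr)n}\bigr)\le e^{-cnr^3},\qquad
\delta\bigl(\cH_{(1+Cr)n},\cE_n\bigr)\le e^{-cnr^3}.
\]
\end{enumerate}
In particular, if $d+\log p=o(n)$, the choice $r=(D/n)^{1/4}$ makes the sample
size factors tend to one, and the errors are smaller than any negative power
of $np$.
\end{theorem}

The main step towards these results is a pair of approximate factorizations of
Gaussian experiments.

\begin{proposition}\label{prop:factor}
In the setting of Theorem \ref{thm:sharp}(a), there are a number $0<v\le Crn$
and experiments $\cF^-,\cF^+$ on $\Theta(\Omega_0,r)$ such that
\[
\Delta\bigl(\cG^{\Omega_0}_{n+2v},\ \cE_n\otimes\cF^-\bigr)\le e^{-cnr^3},
\qquad
\Delta\bigl(\cG^{\Omega_0}_{4v},\ \cF^-\otimes\cF^+\bigr)\le e^{-cnr^3}.
\]
\end{proposition}

Thus the sample becomes a Gaussian shift experiment when $\cF^-$ is adjoined to
it, and $\cF^-$ can itself be simulated from a small amount of Gaussian
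information.

\medskip\noindent\textbf{Remarks on the equivalence.}\ \
The kernels do not depend on a loss function, a prior or a submodel. Let $R$
denote the minimax risk over any subset of $\cP_G(\ve_0)$, or the Bayes risk
for any prior on it, under any loss with values in $[0,1]$. Then
\[
R(\cG_{Cn})-e^{-cn}\le R(\cE_n)\le R(\cG_{cn})+e^{-cn},
\]
and Theorem \ref{thm:sharp} gives the corresponding inequalities with factors
$1\pm Cr$. This covers estimation in any norm, selection of edges within $G$,
testing, estimation of functionals and confidence sets. Risks transfer at each
parameter, so adaptation results and their impossibility theorems transfer too.

As an illustration, let $G$ be the banded graph of order $k$, with
$k+\log p\le cn$. Each absolute row sum of the noise in $\cG_{cn}$, restricted
to the band, has mean at most $Ck/\sqrt n$ and sub-Gaussian fluctuations of
order $\sqrt{k/n}$. The simulated matrix therefore estimates $\Omega$ at the
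rate $\{k(k+\log p)/n\}^{1/2}$ in the $L_\infty$-operator norm of \cite{BG}.

The kernels are built from conditional distributions of explicit measures. We
do not claim that they can be sampled in polynomial time.

\subsection{Bayesian inference}

Let $Y$ be the matrix produced from the sample by the first kernel in
\eqref{mainbounds}. For any prior, form the posterior given $Y$ using the
Gaussian likelihood. Up to an error $e^{-cn}$, this random measure has the same
frequentist law as in the sequence model. Statements in probability about
sequence model posteriors, such as the contraction results for sparse priors in
\cite{CvdV}, thus apply to the entries of a precision matrix on $G$. The
efficient version gives the following.

\begin{corollary}\label{cor:bayes}
Under the conditions of Theorem \ref{thm:sharp}, let $N=(1-Cr)n$. There are
randomized statistics $\widehat\Omega_0$ and $\widehat\Omega$ of the sample
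such that
$\Pi=\N(\widehat\Omega,\{N\mathcal I(\widehat\Omega_0)\}^{-1})$ has the
following properties at every $\Omega\in\cP_G(\ve_0)$.
\begin{enumerate}
\item[(a)] If a Borel set $S=S(\widehat\Omega_0)\subset\cM_G$ satisfies
$\Pi(\widehat\Omega+S)=1-\alpha$, then
\[
\bigl|\P_\Omega(\Omega\in\widehat\Omega+S)-(1-\alpha)\bigr|\le e^{-cnr^3}.
\]
\item[(b)] With probability at least $1-e^{-cnr^3}$, the covariance of $\Pi$
lies between $1-Cr$ and $1+Cr$ times the Cram\'er--Rao bound
$\{n\mathcal I(\Omega)\}^{-1}$.
\end{enumerate}
\end{corollary}

Here $\Pi$ is the posterior under a flat prior in the second stage of $\cH_N$.
It conditions on a randomized statistic, so it differs from the $G$-Wishart
posterior given the full sample. The corollary supplies the two practical
conclusions of a Bernstein--von Mises theorem, coverage and efficiency,
whenever $d+\log p=o(n)$.

\section{Approximately banded matrices and unknown graphs}\label{sec:band}

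For a sequence $\gamma(k)\downarrow0$, Banerjee and Ghosal \cite{BG} considered
the class
\[
\mathcal U(\ve_0,\gamma)=\Bigl\{\Omega:\
\ve_0I\preceq\Omega\preceq\ve_0^{-1}I,\ \
\max_j\sum_{i:\,|i-j|>k}|\omega_{ij}|\le\gamma(k)\ \text{for all }k\ge1\Bigr\}.
\]
No entry is required to vanish. The equivalence turns out to hold exactly when
the entries at lags beyond a multiple of $n$ carry negligible information.

\begin{theorem}\label{thm:band}
Sampling and the sequence model are equivalent up to constants on
$\mathcal U(\ve_0,\gamma)$ if and only if $\log p=O(n)$ and, for some fixed
integer $B$,
\begin{equation}\label{bandcond}
np\,\gamma(Bn)^2\,\mathbf 1\{p>Bn\}\to0.
\end{equation}
\end{theorem}

For the three profiles considered in \cite{BG}, the criterion is as follows.
\begin{enumerate}
\item Under exact banding it is $\log p=O(n)$.
\item Under exponential decay it is again $\log p=O(n)$.
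\item Under polynomial decay $\gamma(k)\asymp k^{-\alpha}$ it is
$p=o(n^{2\alpha-1})$ if $\alpha>1$, and $p=O(n)$ if $\alpha\le1$.
\end{enumerate}

Sparsity alone does not lead to an equivalence when $p\gg n$.

\begin{theorem}\label{thm:unknown}
Let $d\ge1$, and let the parameter set be the union of $\cP_G(\ve_0)$ over all
graphs $G$ of maximum degree at most $d$. Sampling and the sequence model are
equivalent up to constants if and only if $p=O(n)$.
\end{theorem}

The failure is caused by weak edges. Consider a subclass on which the graph can
be selected, with uniformly vanishing error probability, in both experiments.
One may use half of the data for selection and apply Theorem \ref{thm:main} to
the other half. On such a subclass $d+\log p=O(n)$ is again sufficient.

\section{Proofs}\label{sec:proofs}

\subsection{An interpolation lemma}

Let $L$ be a linear space of symmetric $p\times p$ matrices containing $I$. Let
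$\pr$ be the orthogonal projection onto $L$, and let $W$ be a standard Gaussian
vector of $L$. Denote by $\mu_n$ the law of
$\frac12\sum_{j\le n}\pr(x_jx_j^T)$ for independent $x_j\sim\N_p(0,I)$. By
sufficiency, $\cF(\mu_n)$ is equivalent to observing $n$ samples with precision
matrix $I-\theta$, where $\theta\in L$. The log-Laplace transform of $\mu_n$ is
$\frac n2\sum_{k\ge1}\tr(\theta^k)/k$ for $\|\theta\|<1$. Our aim is to cancel
the terms with $k\ge3$.

Consider $J$ \emph{blocks}. Block $j$ consists of a set $\cZ_j$ and a number
$e_j$. Either $\cZ_j$ is a single real number and $e_j\in\{0,1\}$, or $\cZ_j$
is a pair of non-real conjugates and $e_j=0$. For $s\in[0,1]$ define real
coefficients $a_{j,s},b_{j,s}$ and power sums $\pi_k$ by
\[
q_{j,s}(z)=(1-e_jz)\prod_{\lambda\in\cZ_j}(1-s\lambda z)
=1-a_{j,s}z-b_{j,s}z^2,\qquad
\pi_k=\sum_j\sum_{\lambda\in\cZ_j}\lambda^k.
\]
Fix $V\ge0$. For $x=(x_1,\ldots,x_J)\in(\mathbb R^p)^J$, define a matrix
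$m_s(x)\in L$ and a symmetric operator $\Gamma_s(x)$ on $L$ by
\begin{align*}
m_s(x)&=\tfrac12\sum_ja_{j,s}\pr(x_jx_j^T)-\tfrac12s\pi_1I,\\
\ip{H}{\Gamma_s(x)H}&=\bigl(V-\tfrac12s^2\pi_2\bigr)|H|^2
+\sum_jb_{j,s}|Hx_j|^2.
\end{align*}
Let $\chi$ be a $2$-Lipschitz function of $x$ with values in $[0,1]$, such that
$\Gamma_s(x)\succeq0$ wherever $\chi(x)>0$. With $\phi$ the standard normal
density, put
\begin{equation}\label{mixture}
\nu_s=\int\N\bigl(m_s(x),\Gamma_s(x)\bigr)\,\chi(x)\phi(x)\,dx.
\end{equation}

\begin{lemma}\label{lem:interp}
Let $\theta\in L$, let $K\ge3$ be an integer, and let $\ell,w>0$, $\kappa\ge1$
and $\eta\le1/2$. Suppose that the following hold for all $s\in[0,1]$.
\begin{enumerate}
\item[(i)] $\pi_k=0$ for $3\le k\le K$, and $|\lambda|\le\ell$ in every block.
\item[(ii)] $\Gamma_s(x)\succeq sw\,\Id$ whenever $\chi(x)>0$.
\item[(iii)] $q_{j,s}(\theta)\succeq\kappa^{-1}I$ for all $j$, and
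$\P_s(\chi<1)\le\eta$. Here $\P_s$ makes the $x_j$ independent with laws
$\N_p(0,q_{j,s}(\theta)^{-1})$.
\item[(iv)] $\ell\|\theta\|\le1/4$ and
$\ell w^{-1/2}(\E\|W\|^{K+1})^{1/(K+1)}\le1/8$.
\end{enumerate}
Then, with an absolute constant $C$,
\[
\tv\bigl((\nu_0)_\theta,(\nu_1)_\theta\bigr)
\le C\kappa pJ(1+\ell^{-1})\bigl(2^{-K}+\eta^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
For $z=\theta+i\xi$ with $\xi\in L$, set
\begin{align*}
h_s(x,z)&=\ip{z}{m_s(x)}+\tfrac12\ip{z}{\Gamma_s(x)z}-\tfrac12|x|^2\\
&=-\tfrac12s\pi_1\tr z+\tfrac12\bigl(V-\tfrac12s^2\pi_2\bigr)\tr z^2
-\tfrac12\sum_jx_j^Tq_{j,s}(z)x_j,
\end{align*}
and $\Phi_s(z)=\int\chi(x)e^{h_s(x,z)}dx$. The characteristic function of
$(\nu_s)_\theta$ is $\varphi_s(\xi)=\Phi_s(\theta+i\xi)/\Phi_s(\theta)$. We
have
\begin{equation}\label{split}
e^{h_s(x,\theta+i\xi)}=e^{h_s(x,\theta)}
\exp\bigl\{i\ip{\xi}{m_s(x)+\Gamma_s(x)\theta}
-\tfrac12\ip{\xi}{\Gamma_s(x)\xi}\bigr\}.
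\end{equation}
On $\{\chi>0\}$ the last factor has modulus at most one. By (iii), the first
factor has Gaussian decay in $x$, uniformly in $s$. This justifies the
differentiation and integration by parts below. It also shows that
$|\partial_s\varphi_s(\xi)|$ grows at most quadratically in $\xi$, uniformly
in $s$.

\emph{Step 1: cancellation.} The finite geometric series gives the polynomial
identity
\[
-\partial_sq_{j,s}(z)
=q_{j,s}(z)\sum_{\lambda\in\cZ_j}\frac{\lambda z}{1-s\lambda z}
=q_{j,s}(z)T_j(z)+R_j(z),
\]
where
\[
T_j(z)=\sum_{\lambda\in\cZ_j}\sum_{k=1}^{K-1}s^{k-1}\lambda^kz^k,\qquad
R_j(z)=\sum_{\lambda\in\cZ_j}s^{K-1}(\lambda z)^K\,
\frac{q_{j,s}(z)}{1-s\lambda z}.
\]
The last quotient is one of the polynomials $1$, $1-z$ and $1-s\bar\lambda z$.
By (i), $\sum_jT_j(z)=\pi_1z+s\pi_2z^2$. Therefore
\[
2\,\partial_sh_s=\sum_j\bigl\{x_j^Tq_{j,s}(z)T_j(z)x_j-\tr T_j(z)
+x_j^TR_j(z)x_j\bigr\}.
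\]
The divergence in $x_j$ of $\chi e^{h_s}T_j(z)x_j$ equals
\[
e^{h_s}\bigl\{\chi\tr T_j(z)+(\nabla_j\chi)^TT_j(z)x_j
-\chi\,x_j^Tq_{j,s}(z)T_j(z)x_j\bigr\},
\]
and it integrates to zero. Consequently
\begin{equation}\label{deriv}
2\,\partial_s\Phi_s(z)=\int F_x(z)e^{h_s(x,z)}dx,\qquad
F_x(z)=\sum_j\bigl\{(\nabla_j\chi)^TT_j(z)x_j+\chi\,x_j^TR_j(z)x_j\bigr\}.
\end{equation}

\emph{Step 2: smoothing.} Let $s>0$. The gradient $\nabla\chi$ vanishes almost
everywhere on $\{\chi=0\}$ and on $\{\chi=1\}$. In particular, (ii) applies to
almost every $x$ that contributes to \eqref{deriv}. Let $W'$ be an independent
copy of $W$, and put $Z=\theta+(sw)^{-1/2}(W+iW')$. The density of $\P_s$ is
proportional to $e^{h_s(x,\theta)}$, and $\E_s\chi\ge1/2$. By \eqref{split},
\eqref{deriv} and Lemma \ref{lem:hermite}, the function
$\xi\mapsto\partial_s\Phi_s(\theta+i\xi)/\Phi_s(\theta)$ is the Fourier
transform of a complex measure of total mass at most
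\[
\beta_s=\E_s\E_Z|F_x(Z)|.
\]
Taking $\xi=0$ gives $|\partial_s\Phi_s(\theta)|/\Phi_s(\theta)\le\beta_s$. By
the quotient rule, $\partial_s\varphi_s$ is the Fourier transform of a measure
of total mass at most $2\beta_s$. Testing against Schwartz functions bounded by
one and integrating in $s$, we obtain
\begin{equation}\label{tvint}
\tv\bigl((\nu_0)_\theta,(\nu_1)_\theta\bigr)\le\int_0^1\beta_s\,ds.
\end{equation}

\emph{Step 3: the remainder.} Put $U=\ell\sqrt s\,\|Z\|$. By (iv) and
Minkowski's inequality, $\E U^k\le2^{-k}$ for $k\le K+1$. Since $K\ge3$,
\begin{align*}
\max_j\|T_j(Z)\|&\le2\sum_{k=1}^{K-1}s^{k/2-1}U^k
\le2s^{-1/2}\sum_{k=1}^{K-1}U^k,\\
\max_j\|R_j(Z)\|&\le2s^{K/2-1}U^K\bigl\{1+(1+\ell)\|Z\|\bigr\}
\le2(1+\ell^{-1})U^K(1+U).
\end{align*}
Their expectations are at most $2s^{-1/2}$ and $3(1+\ell^{-1})2^{-K}$,
respectively. Also $\E_s|x|^2\le\kappa pJ$, and the Cauchy--Schwarz inequality
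gives $\E_s(|\nabla\chi||x|)\le2(\eta\kappa pJ)^{1/2}$. Thus
\[
\beta_s\le4s^{-1/2}(\eta\kappa pJ)^{1/2}+3(1+\ell^{-1})2^{-K}\kappa pJ,
\]
and \eqref{tvint} completes the proof.
\end{proof}

For a finite list $x$ of vectors, define the $1$-Lipschitz functions
\[
S^+(x)=\max_{H\in L,\,|H|=1}\Bigl(\sum_j|Hx_j|^2\Bigr)^{1/2},\qquad
S^-(x)=\min_{H\in L,\,|H|=1}\Bigl(\sum_j|Hx_j|^2\Bigr)^{1/2}.
\]
With $C_1\ge1$ and $c_1$ from Lemma \ref{lem:gram}, our cutoffs will be
\[
\chi_K^+=\min\{1,(C_1\sqrt K+1-S^+)_+\},\qquad
\chi_n^-=\min\{1,(S^--c_1\sqrt n+1)_+\}.
\]
A multiset closed under conjugation is split into blocks with $e_j=0$, unless
we say otherwise. A real singleton then has $b_{j,s}=0$, and a conjugate pair
has $b_{j,s}=-s^2|\lambda|^2$. If all its elements have modulus at most $\ell$,
then wherever $\chi^+_K(x)>0$,
\begin{equation}\label{cost}
\sum_jb_{j,s}|Hx_j|^2\ge-4C_1^2s^2\ell^2K\,|H|^2,\qquad H\in L.
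\end{equation}

\subsection{Construction of the kernels}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
Take $L=\Sigma_0^{1/2}\cM_G\Sigma_0^{1/2}$, which contains $I$, and use the
parameter $\theta=I-\Sigma_0^{1/2}\Omega\Sigma_0^{1/2}\in L$. The vectors
$\Omega_0^{1/2}X_j$ have precision matrix $I-\theta$. Hence
\begin{equation}\label{identify}
\cE_n\cong\cF(\mu_n),\qquad\cG^{\Omega_0}_{2V}\cong\cF(\g_V).
\end{equation}
Set
\[
\rho=4r/\ve_0,\qquad\ell=1/\rho,\qquad K=\lceil18n\rho^3\rceil,\qquad
v=C_2K\ell^2,\qquad w=v/2,
\]
where $C_2=128C_1^2$. The restrictions on $r$ ensure that $\rho\le1/4$, that
$K\le n$, and that $K$ exceeds any prescribed constant multiple of $D$. Also
$v\le Crn$, and $\|\theta\|\le\rho/4$ on $\Theta(\Omega_0,r)$. Together with
Lemma \ref{lem:gram}(a), this gives (iv).

Let $\cZ^\pm$ be the multisets of Lemma \ref{lem:roots} for these $n,\rho,K$.
Let $\nu^\pm$ be the measure \eqref{mixture} at $s=1$ built from $\cZ^\pm$,
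with $V=v$ and $\chi=\chi_K^+$. By \eqref{cost}, its covariances are at least
$w\,\Id$, so it is a positive measure. Put $\cF^\pm=\cF(\nu^\pm)$. We apply
Lemma \ref{lem:interp} twice.

First, use $n$ copies of the singleton $\{1\}$ together with $\cZ^-$. Take
$V=v+n/2$, and apply the cutoff $\chi_K^+$ only to the vectors belonging to
$\cZ^-$. Here $\pi_1=\pi_2=n$, and $\pi_k=0$ for $3\le k\le K$. The measure
$\nu_0$ is a multiple of $\g_{v+n/2}$. Since $V-\pi_2/2=v$, the measure $\nu_1$
is a translate of $\mu_n*\nu^-$.

Second, use $\cZ^-$ together with $\cZ^+$. Take $V=2v$, and let $\chi$ be the
product of their two cutoffs. Now $\pi_k=0$ for $1\le k\le K$. The measure
$\nu_0$ is a multiple of $\g_{2v}$, and $\nu_1=\nu^-*\nu^+$.

In both cases (i) holds, and (ii) follows from \eqref{cost}. Since
$|\lambda|\|\theta\|\le1/4$, we have $q_{j,s}(\theta)\succeq(9/16)I$. In
particular, all the Laplace transforms are finite. Lemma \ref{lem:gram}(b)
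gives (iii) with $\kappa=2$ and $\eta=2e^{-K}$. As $J\le2n$, both total
variation errors are at most $Cnp\,e^{-K/2}\le e^{-cnr^3}$, uniformly in
$\theta$. The proposition follows from \eqref{conv} and \eqref{identify}.
\end{proof}

\begin{proof}[Proof of the first bound in \eqref{mainbounds}]
Take $L=\cM_G$ and $\theta=I-\Omega$, so that $\|\theta\|\le\ve_0^{-1}$. Let
$\tau>0$ be a small constant. Use $n$ blocks with $\cZ_j=\{-\tau\}$ and
$e_j=1$. For these blocks,
\[
q_{j,s}(z)=(1-z)(1+s\tau z),\qquad b_{j,s}=s\tau.
\]
Add the multiset $-\tau\cZ^-$, where $\cZ^-$ comes from Lemma \ref{lem:roots}
with $\rho=1/4$ and $K=n$. Then (i) holds with $\ell=4\tau$, and
$\pi_2=n\tau^2$. Take $V=0$. Let $\chi$ be the product of $\chi^-_n$ on the
first $n$ vectors and $\chi^+_n$ on the others.

Since $n\ge CD$, we may assume $c_1\sqrt n\ge2$. On $\{\chi>0\}$, inequality
\eqref{cost} gives
\[
\Gamma_s(x)\succeq
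\bigl(\tfrac14c_1^2s\tau n-\tfrac12s^2\tau^2n-64C_1^2s^2\tau^2n\bigr)\Id.
\]
The gain is linear in $\tau$ and the losses are quadratic. For small $\tau$,
condition (ii) therefore holds with $w=c_1^2\tau n/8$. The two quantities in
(iv) are at most $4\tau/\ve_0$ and $C\sqrt\tau$, so (iv) also holds for small
$\tau$. Fix such a $\tau$, depending only on $\ve_0$.

For $j\le n$, the eigenvalues of $q_{j,s}(\theta)=\Omega(I+s\tau\theta)$ lie in
$[\ve_0/2,2/\ve_0]$. For the other blocks, $q_{j,s}(\theta)\succeq(9/16)I$. By
Lemma \ref{lem:gram}(b) and (c), condition (iii) holds with $\kappa=2/\ve_0$
and $\eta=2e^{-n/64}$. Lemma \ref{lem:interp} yields
$\tv((\nu_0)_\theta,(\nu_1)_\theta)\le e^{-cn}$.

At $s=0$ we have $\Gamma_0=0$ and
$m_0(x)=\frac12\sum_{j\le n}\pr(x_jx_j^T)$. Thus $(\nu_0)_\theta$ differs from
$(\mu_n)_\theta$ only through the weight $\chi/\E_0\chi$, and their distance is
at most $\eta$. At $s=1$ every covariance in \eqref{mixture} is at least
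$w\,\Id$. Hence $\nu_1=\g_w*\nu'$ for a positive measure $\nu'$ that does not
depend on $\theta$. By \eqref{conv} and \eqref{identify} with $\Omega_0=I$, we
get $\delta(\cE_n,\cG_{2w})\le e^{-cn}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(a) The second bound follows from the first factorization in Proposition
\ref{prop:factor} by discarding $\cF^-$.

For the first bound, split the sample into parts of sizes
$m=\lceil C_3rn\rceil$ and $n'=n-m$. For small $r$ we have $n'\ge n/2$. Apply
Proposition \ref{prop:factor} with $n'$ in place of $n$. If $C_3$ is large
enough, the first bound in \eqref{mainbounds} and \eqref{addnoise} give
$\delta(\cE_m,\cG^{\Omega_0}_{4v})\le e^{-cm}$. We can therefore pass through
the chain
\[
\cE_{n'}\otimes\cE_m\ \longrightarrow\
\cE_{n'}\otimes\cG^{\Omega_0}_{4v}\ \longrightarrow\
\cE_{n'}\otimes\cF^-\ \longrightarrow\
\cG^{\Omega_0}_{n'+2v}
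\]
with total error at most $e^{-cnr^3}$. Finally, $n'+2v\ge(1-Cr)n$.

(b) If $\|Y_0-\Omega\|\le r/4$, then $\|\widehat\Omega_0-\Omega\|\le r$. The
pilot noise is $\{2/(rn)\}^{1/2}W$, with $W$ standard Gaussian on $\cM_G$. By
Lemma \ref{lem:gram}(a), $\E\|W\|\le C\sqrt D$. Gaussian concentration gives
\begin{equation}\label{pilot}
\P\bigl(\|\widehat\Omega_0-\Omega\|>r\bigr)
\le\P\bigl(\|W\|>(nr^3/32)^{1/2}\bigr)\le e^{-cnr^3}.
\end{equation}
To simulate $\cH_{(1-Cr)n}$, use $\lceil Crn\rceil$ observations to simulate
$Y_0$. Apply to the remaining, independent, observations the first kernel of
(a) centered at $\widehat\Omega_0$. In the other direction, apply to
$\widehat\Omega$ the second kernel of (a) centered at $\widehat\Omega_0$. The
net is finite, so these rules are measurable. The error bounds follow from (a)
and \eqref{pilot}, after adjusting the constants.
\end{proof}

\begin{proof}[Proof of the second bound in \eqref{mainbounds}]
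Let $r$ be a small constant. The hypothesis of Theorem \ref{thm:sharp} then
follows from $n\ge CD$. Split $\cG_{Cn}$ into $\cG_{rn}$ and an independent
remainder. For large $C$, \eqref{addnoise} shows that the remainder can
simulate exactly the second stage required in Theorem \ref{thm:sharp}(b). The
second bound of that theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bayes}]
In $\cH_N$, the conditional law of $\Omega-\widehat\Omega$ given $Y_0$ is
exactly $\N(0,\{N\mathcal I(\widehat\Omega_0)\}^{-1})$. Thus the coverage in
(a) is exactly $1-\alpha$. On the event $\|\widehat\Omega_0-\Omega\|\le r$, the
matrix $\widehat\Omega_0^{-1}$ lies between $(1\pm Cr)\Omega^{-1}$. Since
$\tr(H\Sigma H\Sigma)$ is monotone in $\Sigma\succeq0$, part (b) holds in
$\cH_N$ by \eqref{pilot}. Theorem \ref{thm:sharp}(b) transfers both statements
to the sample.
\end{proof}

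\subsection{Necessity of the conditions}

\begin{proof}[Proof of the characterization in Theorem \ref{thm:main}]
If $d+\log p=O(n)$, apply \eqref{mainbounds} with a large fixed multiple of $n$
in place of $n$. This gives \eqref{equiv}.

For the converse, pass to a subsequence and rescale the sample size. It is
enough to show that $\delta(\cE_n,\cG_{an})\not\to0$ for every fixed $a>0$,
when either $d/n\to\infty$ or $(\log p)/n\to\infty$.

Suppose that $d/n\to\infty$, and let vertex $1$ have $d$ neighbors. Put
$h=n^{-1/2}\min(d/n,n)^{1/4}$. Then $h\to0$, $h\sqrt n\to\infty$ and
$h^2n^2/d\to0$. Give the neighbors independent coefficients
$\beta_i=\pm\sqrt{h/d}$ with uniform signs, and put $\beta_i=0$ elsewhere.
Define $\Omega_\beta$ by
\[
x^T\Omega_\beta x=x_1^2+\sum_{i>1}(x_i-\beta_ix_1)^2.
\]
It belongs to $\cP_G(\ve_0)$ for large $n$, and its first diagonal entry is
$1+h$. The first coordinate of the data has the same law under $\Omega_\beta$
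as under $I$. Condition on it, and put $\varsigma=\sum_{l\le n}X_{l1}^2$. The
likelihood ratio of the mixture over $\beta$ to the null $I$ has conditional
second moment
\[
\E e^{\varsigma\beta^T\beta'}=\cosh(\varsigma h/d)^d
\le\exp\{\varsigma^2h^2/(2d)\},
\]
where $\beta'$ is an independent copy of $\beta$. This tends to one uniformly
on $\{\varsigma\le2n\}$, an event of probability tending to one. The mixture
and the null therefore merge in total variation in $\cE_n$. In $\cG_{an}$, the
entry $Y_{11}$ distinguishes them with vanishing error. Hence
$\liminf\delta(\cE_n,\cG_{an})\ge1/2$.

Suppose that $(\log p)/n\to\infty$. Give $\Omega$ a prior under which it is
diagonal with independent entries, each equal to $2$ with probability $2^{-n}$
and to $1$ otherwise. The task is to name an index $i$ with $\omega_{ii}=2$. In
$\cE_n$, the likelihood ratio of $2$ to $1$ at any coordinate is at most
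$2^{n/2}$. All the posterior odds are then at most $2^{1-n/2}$, so the success
probability tends to zero.

In $\cG_{an}$ the likelihood ratio is $\exp\{an(Y_{ii}-3/2)/2\}$. The posterior
odds are at least $(e/2)^n$ whenever $Y_{ii}\ge3/2+2/a$. These events are
independent, and each has probability at least $e^{-C_an}$ for a constant
$C_a$. With probability tending to one, at least one of them occurs. The Bayes
success probability thus tends to one, and $\delta(\cE_n,\cG_{an})\to1$.
\end{proof}

For Section \ref{sec:band} we need one more obstruction. Let $p\ge2k$. Take
$\lfloor p/(2k)\rfloor$ disjoint intervals of $2k$ consecutive vertices, and
let $\mathcal K$ be the graph that joins the two halves of each interval
completely. A \emph{signed matching} is a symmetric matrix with entries $\pm1$
on a perfect matching of $\mathcal K$ and zeros elsewhere.

\begin{lemma}\label{lem:match}
For every $a>0$ there is an integer $B_0$ with the following property. Let
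$t_0>0$, $k=B_0n$ and $p\ge2k$. Suppose that, along a sequence of sample sizes,
the parameter set contains $I-\tau M$ for every signed matching $M$ and every
$0\le\tau\le t_0(np)^{-1/2}$. Then $\delta(\cE_n,\cG_{an})\not\to0$ along that
sequence.
\end{lemma}

\begin{proof}
Suppose that there are kernels with errors $\delta_n\to0$. Write $\E_0$ for the
joint expectation of the sample and the output $Y$ when $\Omega=I$. A perfect
matching has $m=k\lfloor p/(2k)\rfloor\ge p/4$ edges. Fix
$0<t\le\min(1,t_0/2)$ and put $\tau=t(nm)^{-1/2}$. For an edge $e=\{i,j\}$, let
$S_e=\sum_lX_{li}X_{lj}$ and $Z_e=-\sqrt{an}\,Y_{ij}$. For a signed matching
$M$ with signs $\epsilon_e$, put
\[
U_M=(nm)^{-1/2}\sum_{e\in M}\epsilon_eS_e,\qquad
V_M=m^{-1/2}\sum_{e\in M}\epsilon_eZ_e.
\]

The likelihood ratio of $I-\tau M$ to $I$ in $\cE_n$ is
$\Lambda_M=(1-\tau^2)^{nm/2}e^{tU_M}$. Direct calculation gives $\E_0U_M=0$,
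$\E_0U_M^2=1$,
\[
\E_0(\Lambda_MU_M)=\frac t{1-\tau^2}\to t,\qquad
\E_0\Lambda_M^2=\frac{(1-\tau^2)^{nm}}{(1-4\tau^2)^{nm/2}}\to e^{t^2}.
\]
Hence $\E_0(\Lambda_M-1-tU_M)^2\to e^{t^2}-1-t^2\le t^4$. In $\cG_{an}$, the
statistic $V_M$ is $\N(0,1)$ under $I$ and $\N(t\sqrt a,1)$ under $I-\tau M$.
Therefore $\E_0\{(\Lambda_M-1)\sin V_M\}=e^{-1/2}\sin(t\sqrt a)+o(1)$, and
uniformly in $M$,
\begin{equation}\label{lower}
t\,\E_0(U_M\sin V_M)\ge e^{-1/2}\sin(t\sqrt a)-t^2-o(1).
\end{equation}

By a maximal coupling, we may change $Y$ on an event of probability at most
$\delta_n$ so that the $Z_e$ are exactly independent standard normal variables
under $\E_0$. This alters the left side of \eqref{lower} by at most
$2\sqrt{\delta_n}$. The average of $U_M\sin V_M$ over the signs is
$(m\sqrt n)^{-1}\sum_{e\in M}S_e\psi_e$, where
\[
\psi_e=\sqrt m\,\sin(Z_e/\sqrt m)
\prod_{e'\in M,\,e'\ne e}\cos(Z_{e'}/\sqrt m).
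\]
By the law of large numbers and dominated convergence,
$\E_0(\psi_e-e^{-1/2}Z_e)^2\to0$. Also $\E_0S_e^2=n$. Now average over $k$
perfect matchings that partition the edges of $\mathcal K$. The average of
$\E_0(U_M\sin V_M)$ is
\begin{equation}\label{average}
\frac{e^{-1/2}}{mk\sqrt n}\sum_{e\in\mathcal K}\E_0(S_eZ_e)+o(1).
\end{equation}

On one interval the $Z_e$ form a standard Gaussian $k\times k$ matrix $Z$, and
$\sum_eS_eZ_e\le\frac12\|Z\|\sum_{l,i}X_{li}^2$, with $i$ ranging over the
interval. Since $\E\|Z\|^2\le Ck$, the Cauchy--Schwarz inequality bounds the
expectation by $Cnk^{3/2}$, whatever the dependence between $Z$ and the sample.
There are $m/k$ intervals, so \eqref{average} is at most $C\sqrt{n/k}+o(1)$.
Combining this with \eqref{lower}, we get
$e^{-1/2}\sin(t\sqrt a)\le t^2+CtB_0^{-1/2}$. Divide by $t$ and let
$t\downarrow0$. This gives a contradiction once $B_0>eC^2/a$.
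\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:band}]
Suppose that the two conditions hold, and put $k=Bn$. Let $\Omega^{(k)}$ be
obtained from $\Omega$ by deleting the entries at lags above $k$. Then
\[
\|\Omega-\Omega^{(k)}\|\le\gamma(k)\to0,\qquad
|\Omega-\Omega^{(k)}|^2\le p\,\gamma(k)^2\,\mathbf 1\{p>k\}.
\]
For large $n$, therefore, $\Omega^{(k)}\in\cP_G(\ve_0/2)$ for the banded graph
$G$ of order $k$. At any sample size $O(n)$ and in either experiment, the
Kullback--Leibler divergence between the laws at $\Omega$ and $\Omega^{(k)}$ is
$O(n|\Omega-\Omega^{(k)}|^2)$. It tends to zero uniformly by \eqref{bandcond}.
By Pinsker's inequality, the kernels of Theorem \ref{thm:main} for
$\cP_G(\ve_0/2)$ establish \eqref{equiv} on $\mathcal U(\ve_0,\gamma)$.

Conversely, suppose that \eqref{equiv} holds with the constant $A$. The class
contains the diagonal matrices used in the proof of Theorem \ref{thm:main}, so
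$\log p=O(n)$. Let $B_0$ be given by Lemma \ref{lem:match} for $a=1/A$, and put
$B=2AB_0$ and $k=AB_0n$. If \eqref{bandcond} fails, then along a subsequence
$p>2k$ and $\gamma(2k)\ge t_0(Anp)^{-1/2}$ for some $t_0>0$. A signed matching
has at most one nonzero entry in each row, at a lag below $2k$. As $\gamma$ is
nonincreasing, $I-\tau M\in\mathcal U(\ve_0,\gamma)$ for
$0\le\tau\le t_0(Anp)^{-1/2}$ and large $n$. Lemma \ref{lem:match}, at sample
size $An$, contradicts \eqref{equiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unknown}]
If $p=O(n)$, apply Theorem \ref{thm:main} to the complete graph. Otherwise
$p/n\to\infty$ along a subsequence. The parameter set contains $I-\tau M$ for
every signed matching $M$ and $0\le\tau\le1/2$. Lemma \ref{lem:match} rules out
\eqref{equiv} for every $A$.
\end{proof}

\appendix
\section{Appendix: Proofs of auxiliary results}

The first lemma supplies the complex numbers that cancel the higher cumulants.

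\begin{lemma}\label{lem:roots}
Let $0<\rho\le1/4$, and let $K\ge\max(3,18n\rho^3)$ be an integer. There are
multisets $\cZ^+$ and $\cZ^-$, each closed under conjugation and consisting of
at most $K$ complex numbers of modulus at most $1/\rho$, such that
\[
\sum_{\lambda\in\cZ^\pm}\lambda^k=
\begin{cases}0,&k=1,2,\\ \pm n,&3\le k\le K.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $f(z)=\exp(\mp n\sum_{k\ge3}z^k/k)$. For $|z|\le2\rho$ the exponent has
modulus at most $6n\rho^3$. Let $Q$ be the Taylor polynomial of $f$ of order
$K$, which has real coefficients. For $|z|\le\rho$, Cauchy's estimates give
\[
|f(z)-Q(z)|\le e^{6n\rho^3}2^{-K}<e^{-6n\rho^3}\le|f(z)|.
\]
So $Q$ has no zero in this disc, and $Q(z)=\prod_\lambda(1-\lambda z)$ with
$|\lambda|\le1/\rho$. Near zero,
$-\sum_k(\sum_\lambda\lambda^k)z^k/k=\log Q(z)=\log f(z)+O(z^{K+1})$. Comparing
coefficients gives the result.
\end{proof}

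The second lemma is a form of the classical representation of Hermite
polynomials by complex Gaussian variables.

\begin{lemma}\label{lem:hermite}
Let $F$ be a polynomial on the complexification of $L$, and let $\varphi$ be
the characteristic function of a normal law on $L$ with covariance
$\Gamma\succeq u\,\Id$, where $u>0$. Then $F(\theta+i\xi)\varphi(\xi)$ is the
Fourier transform of a complex measure of total mass at most
$\E|F(\theta+u^{-1/2}(W+iW'))|$, where $W$ and $W'$ are independent standard
Gaussian vectors of $L$.
\end{lemma}

\begin{proof}
The law of $W+iW'$ is invariant under multiplication by complex numbers of
modulus one. Hence $\E f(\zeta+W+iW')=f(\zeta)$ for every polynomial $f$. A
shift of $W$ then gives
\[
\E\bigl\{f(W+iW')e^{\ip{\zeta}{W}}\bigr\}=f(\zeta)e^{\ip{\zeta}{\zeta}/2}
\]
for real $\zeta$, and for complex $\zeta$ by analyticity. Take
$f(y)=F(\theta+u^{-1/2}y)$ and $\zeta=i\sqrt u\,\xi$. This proves the claim for
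$\N(0,u\,\Id)$. The general case follows by convolution with a normal law of
covariance $\Gamma-u\,\Id$.
\end{proof}

The last lemma uses Gaussian concentration and two published bounds. First, a
standard Gaussian $J\times m$ matrix has expected norm at most
$\sqrt J+\sqrt m$. For $J\ge m$, its least singular value is below
$\sqrt J-\sqrt m-t$ with probability at most $e^{-t^2/2}$
\cite[Theorem II.13]{DS}. Second, a symmetric $p\times p$ matrix with
independent $\N(0,\sigma_{ij}^2)$ entries on and above the diagonal has
expected norm at most an absolute constant times
\[
\max_i\Bigl(\sum_j\sigma_{ij}^2\Bigr)^{1/2}+\max_{i,j}\sigma_{ij}\sqrt{\log p};
\]
see \cite[Theorem 1.1]{BvH}. We also use that increasing the covariance of a
centered Gaussian vector increases the expectation of any norm, which follows
from Jensen's inequality.

\begin{lemma}\label{lem:gram}
Let $\Omega_0\in\cP_G(\ve_0)$, $L=\Sigma_0^{1/2}\cM_G\Sigma_0^{1/2}$ and
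$K\ge D$. There are constants $C_1\ge1$ and $c_1>0$, depending only on $\ve_0$,
for which the following hold.
\begin{enumerate}
\item[(a)] $(\E\|W\|^{K+1})^{1/(K+1)}\le C_1\sqrt K$.
\item[(b)] If $x$ consists of at most $K$ independent centered Gaussian vectors
with covariances at most $2I$, then $\P(S^+(x)>C_1\sqrt K)\le e^{-K}$.
\item[(c)] Let $\Omega_0=I$ and $n\ge64D$. If $x$ consists of $n$ independent
centered Gaussian vectors with a common covariance at least $(\ve_0/2)I$, then
$\P(S^-(x)<c_1\sqrt n)\le e^{-n/64}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The matrix $\widetilde W=\Omega_0^{1/2}W\Omega_0^{1/2}$ is a Gaussian
vector of $\cM_G$ with covariance at most $\ve_0^{-2}\Id$, and
$\|W\|\le\ve_0^{-1}\|\widetilde W\|$. The bound of \cite{BvH} gives
$\E\|W\|\le C\sqrt D$. The operator norm is $1$-Lipschitz on $L$, so
concentration bounds the required moment by $C\sqrt D+C\sqrt{K+1}$.

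(b) Write $H=\Sigma_0^{1/2}\widetilde H\Sigma_0^{1/2}$, where
$\widetilde H\in\cM_G$ and $|\widetilde H|\le|H|/\ve_0$. Put
$y_j=\Sigma_0^{1/2}x_j$. Let $h_i$ be the $i$th column of $\widetilde H$,
restricted to $i$ and its neighbors. Let $\mathsf Y_i$ be the matrix whose rows
are the vectors $y_j$ restricted to the same coordinates. Then
\begin{equation}\label{local}
\sum_j|\widetilde Hy_j|^2=\sum_{i=1}^p|\mathsf Y_ih_i|^2,\qquad
\sum_{i=1}^p|h_i|^2=|\widetilde H|^2.
\end{equation}
It follows that $S^+(x)\le\ve_0^{-3/2}\max_i\|\mathsf Y_i\|$. Each
$\mathsf Y_i$ has at most $K$ rows and at most $d+1\le K$ columns, and its rows
are independent with covariances at most $(2/\ve_0)I$. By concentration,
$\|\mathsf Y_i\|\le4(2K/\ve_0)^{1/2}$ except with probability $e^{-2K}$. A
union bound over the $p\le e^K$ vertices gives (b).

(c) By \eqref{local}, $S^-(x)$ is at least the smallest of the least singular
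values of the matrices $\mathsf Y_i$. We have $d+1\le n/16$. Taking
$t=\sqrt n/4$, each of these singular values is at least
$(\ve_0/2)^{1/2}\sqrt n/2$ except with probability $e^{-n/32}$. A union bound
over the $p\le e^{n/64}$ vertices finishes the proof.
\end{proof}

\end{document}
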